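\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\,\mathrm{d}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\meas}{\operatorname{meas}}

\title[Manin's conjecture for cyclic covers]{Manin's conjecture for cyclic covers and weak Campana points attached to hyperplane arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11D45, 11P55, 14G05}

\begin{document}

\begin{abstract}
We count the points at which a product of $n+r$ linear forms in $n$ variables, in general position, is a $k$-th power or is $k$-full. The excess $r$ may be as large as a small multiple of $n$ depending only on $k$. This proves Manin's conjecture, with Peyre's constant, for the corresponding cyclic covers of projective space, and gives the growth predicted by Moerman for weak Campana points. The main tool is a minor arc estimate for sums of overlapping monomials, whose strength does not depend on their degree.
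\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Consider a Fano variety $X$ over $\Q$ with a crepant resolution $\widetilde{X}$ and a dense set of rational points. Write $-K_X = aL$ and let $H$ be a height attached to $L$. According to Manin's conjecture \cite{FMT}, once an exceptional set has been discarded, the number of rational points of height at most $B$ should be
\begin{equation}
\label{Manin}
c_{X,H} B^{a} \log(B)^{\rho - 1} (1+o(1)).
\end{equation}
Here $\rho$ is the Picard rank of $\widetilde{X}$, and the expected value of $c_{X,H}$ is due to Peyre \cite{Peyre}.

We study the cyclic covers $y^k = L_1 \cdots L_m$ of $\PP^{n-1}$, where $L_1, \dots, L_m$ are linear forms in general position. We also study the related condition that $L_1 \cdots L_m$ be $k$-full, that is, divisible by $p^k$ for each of its prime factors $p$. This condition defines the weak Campana points of $\PP^{n-1}$ for the boundary $(1-1/k)\sum_i \{L_i = 0\}$. The problem of counting weak Campana points was raised by Pieropan, Smeets, Tanimoto and V\'arilly-Alvarado \cite{PSTV}, and Moerman \cite[Conjecture 1.4]{Moerman} has proposed an analogue of \eqref{Manin} for them.

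For $m \leq n$, both problems are toric. The first is then covered by the theorem of Batyrev and Tschinkel \cite{BT} (see also the work of la Bret\`eche, Kurlberg and Shparlinski \cite{BKS}), and the second by work of Moerman (see \cite[Section 1]{Moerman}). Streeter \cite{Streeter} has treated certain norm forms, which are toric as well.

For $m > n$, the forms satisfy linear relations, and we know of no earlier asymptotic formula for either problem. The power sieve bounds of Heath-Brown and Pierce \cite{HBP} concern smooth covers. The closest result is due to Benatar, Nishry and Rodgers \cite{BNR}. They consider squarefree integers whose product is a square and which satisfy one relation with coefficients $\pm 1$, and they save a small power of $B$ over the trivial bound for the non-diagonal solutions. If instead each $L_i$ is required to be $k$-full, the variables separate and the question becomes a variant of Waring's problem. It was solved for $m = n+1$ large by Van Valckenborgh \cite{VV} and by Browning and Yamagishi \cite{BY}.

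We shall handle all $m$ up to $(1+\delta_k)n$, for some $\delta_k > 0$. Let $k \geq 2$, $r \geq 1$ and $m = n + r$. It is convenient to take the forms themselves as coordinates. So let $A$ be an integral $r \times m$ matrix with $A\Z^m = \Z^r$, such that any $r$ of its columns $A_1, \dots, A_m$ are linearly independent. The coordinates $x_1, \dots, x_m$ are in general position on the subspace $Ax = 0$, and every family of $m$ rational forms in general position arises in this way. We write $|x| = \max_i |x_i|$ and $\Pi(x) = x_1 \cdots x_m$, and we set
\[
a = \frac{m}{k} - r, \qquad \varrho = \binom{m+k-1}{k} - m.
\]
When $k \mid m$, the cover is the variety $X \subset \PP(1, \dots, 1, m/k)$ given by
\[
Ax = 0, \qquad y^k = \Pi(x),
\]
with the height $H(x:y) = |x|$ for primitive $x \in \Z^m$. These covers depend on $(n-1)(r-1)$ moduli.

Call $x \in \R^m$ \emph{generic} if $\Pi(x) \neq 0$ and
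\begin{equation}
\label{generic}
\det \Big( \sum_{j \in F_1} x_j A_j, \dots, \sum_{j \in F_r} x_j A_j \Big) \neq 0
\end{equation}
for all disjoint non-empty sets $F_1, \dots, F_r \subset \{1, \dots, m\}$ having at most $n$ elements in total. Each determinant is a non-zero polynomial in at most $n$ coordinates, and any $n$ coordinates are independent on $\ker A$. The generic vectors therefore form a dense Zariski open subset of $\ker A$. Some restriction of this kind is necessary. Indeed, if $k = 2$, $A = (1, \dots, 1)$ and $4 \mid m$, the subspace $x_{2j} = -x_{2j-1}$ alone contributes $\gg B^{a+1}$ points. Our counting functions are
\begin{align*}
N_1(B) &= \tfrac12 \# \{ (x,y) \in \Z^{m+1} : x \text{ primitive and generic}, \ Ax = 0, \ |x| \leq B, \ y^k = \Pi(x) \}, \\
N_2(B) &= \tfrac12 \# \{ x \in \Z^{m} : x \text{ primitive and generic}, \ Ax = 0, \ |x| \leq B, \ \Pi(x) \text{ is $k$-full} \}.
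\end{align*}

For $v \in \Z^m$, put $\deg v = v_1 + \dots + v_m$. Let $\V$ be the set of $v \in \Z_{\geq 0}^m$ of degree $k$, so that $\# \V = \varrho + m$. Both problems lead to the torsor equations
\begin{equation}
\label{torsor}
\sum_{i=1}^m M_i(z) A_i = 0, \qquad M_i(z) = \prod_{v \in \V} z_v^{v_i}.
\end{equation}
They have degree $\binom{m+k-1}{k-1}$, which is far too large for Birch's theorem \cite{Birch}. Blomer, Br\"udern, Derenthal and Gagliardi \cite{BBDG} have developed a general method for torsor equations in which each variable belongs to a single monomial. In \eqref{torsor}, however, any two monomials share a variable, so the exponential sum does not factor.

Our argument rests on the fact that no variable belongs to more than $k$ monomials. We group the monomials into blocks and colour the blocks at random. This gives the exponential sum a bilinear structure, in the spirit of the decoupling used by Costello, Tao and Vu \cite{CTV}. The Cauchy--Schwarz inequality and an inequality of Finner \cite{Finner} then bound it by a product of $\gg m$ Weyl sums, whose degree and number of variables depend only on $k$. Each of these saves very little, but the savings multiply. We obtain the following theorem.

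\begin{theorem}
\label{main}
For each $k \geq 2$, there is a constant $C(k)$ with the following property. If $m \geq C(k) r$, then for $i = 1, 2$ there exists $c_i > 0$ such that
\[
N_i(B) = c_i B^{a} \log(B)^{\varrho} (1 + o(1))
\]
as $B \to \infty$. The constant $c_1$ is given by \eqref{c1}. If $k \mid m$, then $X$ has a crepant resolution of Picard rank $\varrho + 1$, and $c_1$ is the constant predicted by Peyre.
\end{theorem}

Thus \eqref{Manin} holds for $X$, with a Zariski closed exceptional set. The exponents for $N_2(B)$ are the ones conjectured by Moerman. We obtain $c_2$ as a convergent series, and we do not compare it with Moerman's Tamagawa constant. Our value of $C(k)$ is very large, whereas $X$ is Fano as soon as $m > kr$. The range $kr < m < C(k) r$ is left open.

\section{Preliminary results}

We write $e(t) = e^{2 \pi i t}$ and we let $\| \alpha \|$ be the distance from $\alpha$ to the nearest integral vector. Random variables take integer values, and $\E$ denotes expectation. Implied constants may depend on $k$, $m$, $A$ and $\varepsilon$. By contrast, the positive constants $C_j$ and $\kappa_j$ depend on $k$ alone.

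\subsection{Three inequalities}

The first one is a special case of \cite[Theorem 2.1]{Finner}.

\begin{lemma}
\label{Finner}
Let $G_1, \dots, G_s$ be non-negative functions of finitely many independent random variables. If each variable occurs in at most $k$ of these functions, then
\[
\E \prod_{j} G_j \leq \prod_{j} \big( \E G_j^k \big)^{1/k}.
\]
\end{lemma}

The second one is Weyl's inequality in a box with unequal sides. It is the case of $\R/\Z$ in \cite[Theorem 8.6]{GT}, as corrected in the erratum. Passing to the monomial basis, and translating the $j$-th variable by at most $N_j$, only changes the constant.

\begin{lemma}
\label{Weyl}
For $s, d \geq 1$, there exists $C = C(s,d) \geq 1$ with the following property. Let $\Psi = \sum_{\nu} \Psi_{\nu} y^{\nu}$ be a real polynomial of degree at most $d$ in at most $s$ independent variables, where $y_j$ is uniform on $N_j$ consecutive integers of $[1, 2N_j]$. Let $0 < \delta \leq 1/2$. If $|\E e(\Psi)| \geq \delta$ and $N_j \geq \delta^{-C}$ for all $j$, then there is a positive integer $q \leq \delta^{-C}$ such that
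\[
\| q \Psi_{\nu} \| \leq \delta^{-C} \prod_j N_j^{-\nu_j} \qquad (\nu \neq 0).
\]
\end{lemma}

The third one replaces a product of many variables by a single uniform variable, without losing a power of $\log(B)$.

\begin{lemma}
\label{smoothing}
Let $y$ be a product of at most $\ell$ independent variables $z_j$, uniform on $[Z_j, 2Z_j)$, where the $Z_j$ are positive integers. Let $Y = \prod_j Z_j$ and let $y^*$ be uniform on $[1, 2^{\ell} Y]$. Let $Q \geq 2$ and $1 \leq q \leq Q$. Assume that $G : \Z \cap [1, 2^{\ell} Y] \to [0,1]$ satisfies
\begin{equation}
\label{Lipschitz}
G(t) - G(t') \ll Q |t - t'| / Y \quad \text{whenever } t \equiv t' \bmod q.
\end{equation}
Then $\E G(y) \ll_{\ell, \varepsilon} Q^{\varepsilon} ( \E G(y^*) + Q^{-1} )$.
\end{lemma}

\begin{proof}
If $Y \leq Q^{4 \ell}$, the divisor bound shows that $y$ takes each value with probability $\ll Q^{\varepsilon} / Y$, which is enough. Otherwise $y = z y'$, where $z$ is a factor whose size $Z$ exceeds $Q^4$. Cut $[1, 2^{\ell} Y]$ into $\lceil Q^2 \rceil$ equal intervals, and cut these into classes modulo $q$. On each resulting cell, $G$ varies by $O(1/Q)$, and $y^*$ lies in the cell with probability $\gg 1/(qQ^2)$.

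Given $y'$, asking that $y$ lie in a cell confines $z$ to an interval of length $\ll Z/Q^2$ and to at most one class modulo $q / \gcd(q,y')$. This has probability $\ll \gcd(q,y') / (qQ^2)$. An integer $d$ divides $z_j$ with probability at most $2/d$, so $\E \gcd(q,y') \leq (2 \tau(q))^{\ell} \ll Q^{\varepsilon}$. Summing over the cells gives the result.
\end{proof}

\subsection{Exponential sums with overlapping monomials}

In this subsection, $\V$ may be any set of non-zero vectors of $\Z_{\geq 0}^m$ of degree at most $k$. Let $Z = (Z_v)_{v \in \V}$ have coordinates in $\{1, 2, 4, \dots\}$, and let $z$ be uniform in the dyadic box $\prod_v [Z_v, 2Z_v)$. For $D \in \Z_{\neq 0}^m$, we write $x = DM(z)$ for the vector with coordinates $D_i M_i(z)$. For $B \geq 2$ and $\alpha \in (\R/\Z)^r$, define
\[
h(\alpha) = \min_{q \geq 1} \max ( q, B \| q \alpha \| ),
\]
so that $1 \leq h(\alpha) \leq B$.

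\begin{lemma}
\label{key}
There exists $C_0$ such that the following holds for $m \geq C_0 r$. Let $\Lambda \geq 1$. Assume that $|D_i| M_i(Z) \leq B$ for all $i$, and that $M_i(Z) \geq B / \Lambda$ for at least $m/2$ indices $i$. Then there is a function $\chi$ from the box to $\{0,1\}$, equal to $1$ whenever $x = DM(z)$ is generic, such that
\[
S(\alpha, \xi) = \E \, \chi(z) e ( \alpha \cdot Ax + \xi \cdot x / B )
\]
satisfies, for all $\xi \in \R^m$,
\begin{equation}
\label{key bound}
\int_{(\R/\Z)^r} h(\alpha) |S(\alpha, \xi)| \D \alpha \ll (\Lambda + |\xi|)^{C_0 r} B^{-r}.
\end{equation}
\end{lemma}

\begin{proof}
We use the constants
\[
\theta = \frac1{4k^2}, \quad K = 4k^3, \quad \theta' = \frac{\theta}{K}, \quad p_0 = \frac{3^{-2k}}{4}, \quad J = 4(k+1)^K, \quad \eta = \frac{p_0}{4kJ}.
\]
The integral never exceeds $B$. If $\Lambda > B^{\eta}$, we may therefore take $\chi = 1$, provided that $C_0 \geq 2/\eta$. So we assume that $\Lambda \leq B^{\eta}$.

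\medskip
\emph{Step 1: blocks.} For $\mathcal{W} \subset \V$, set $\wt(\mathcal{W}) = \sum_{v \in \mathcal{W}} \log(Z_v) / \log(B)$. Let $\V_i = \{ v : v_i > 0 \}$ and let $I$ be the set of $i$ with $M_i(Z) \geq B/\Lambda$. We have $\wt(\V_i) \leq 1$ for all $i$, and $\wt(\V_i) \geq 1/(2k)$ for $i \in I$. For $t > 0$, put
\[
\mathcal{N}_t(i) = \{ j : \wt(\V_i \cap \V_j) \geq t \}.
\]
Since $\sum_j \wt(\V_i \cap \V_j) \leq k$, this set has at most $k/t$ elements. By symmetry, it intersects $\mathcal{N}_t(i')$ for at most $(k/t)^2$ indices $i'$. A greedy choice thus provides at least $(\theta'/k)^2 m/2$ elements of $I$, called \emph{centres}, whose sets $\mathcal{N}_{\theta'}(i)$ are pairwise disjoint.

We partition $\{1, \dots, m\}$ into \emph{blocks}. The \emph{main} blocks are the sets $\mathcal{N}_{\theta}(i)$, where $i$ is a centre. Each contains its centre and has at most $K$ elements. All the other blocks are singletons. We say that $v$ \emph{meets} a block $b$ if $v_j > 0$ for some $j \in b$. If $i$ is the centre of $b$ and $b' \neq b$, then
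\begin{equation}
\label{overlap}
\wt ( \{ v \in \V_i : v \text{ meets } b' \} ) \leq \theta.
\end{equation}
This is clear if $b'$ is not a main block. If it is, then it is disjoint from $\mathcal{N}_{\theta'}(i)$, so the weight is at most $K \theta' = \theta$.

\medskip
\emph{Step 2: colours.} Give the blocks independent uniform colours in $\{0,1,2\}$. Let $b$ be a main block with centre $i$. For $t \in \{1,2\}$, call $v \in \V_i$ \emph{$t$-available} if all the blocks other than $b$ that it meets have colour $t$. Call $b$ \emph{good} if it has colour $0$ and if, for both values of $t$, the $t$-available vectors have weight at least $p_0 \wt(\V_i)$.

We claim that $b$ is good with probability at least $p_0$. Pick $v^{(1)}, v^{(2)} \in \V_i$ independently, with probabilities proportional to $\log(Z_v)$. By \eqref{overlap}, the probability that some block $b' \neq b$ is met by both is at most $k \cdot 2k\theta = 1/2$. Consider the event that $b$ has colour $0$ and that $v^{(t)}$ is $t$-available for $t = 1,2$. When there is no such $b'$, this event prescribes the colours of at most $2k$ blocks. Its probability is therefore at least $2p_0$. On the other hand, its conditional probability given a colouring for which $b$ is not good is at most $p_0$. The claim follows.

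We now fix a colouring for which the set $\mathcal{G}$ of good blocks has at least $\kappa_1 m$ elements, where $\kappa_1 = p_0 (\theta'/k)^2 / 2$.

\medskip
\emph{Step 3: separation of the good blocks.} Let $b \in \mathcal{G}$ have centre $i$. We attach a \emph{type} to each $v$ meeting $b$. It is $3$ if $v$ meets no other block. It is $t \in \{1,2\}$ if $v$ meets other blocks and they all have colour $t$. It is $0$ in the remaining cases. We sort these vectors into \emph{groups}, according to their type and to their restriction $(v_j)_{j \in b}$. There are at most $J$ groups, and a group of type $3$ has a single element. For a group $\mu$, let $(\mu_j)_{j \in b}$ be the common restriction and put
\[
y_{\mu} = \prod_{v \in \mu} z_v, \qquad Y_{\mu} = \prod_{v \in \mu} Z_v.
\]
Thus $x_j = D_j \prod_{\mu} y_{\mu}^{\mu_j}$ for $j \in b$.

Call $\mu$ \emph{small} if $Y_{\mu} \leq B^{\eta}$. We change the type of every small group to $0$, keeping the groups as they are. For $t \in \{1,2\}$, the $t$-available vectors form a union of groups and have weight at least $2J\eta$, so one of these groups is not small. Hence
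\begin{equation}
\label{survive}
\begin{gathered}
\text{among the groups with $\mu_i > 0$, there is one of type $3$,} \\
\text{or there are one of type $1$ and one of type $2$.}
\end{gathered}
\end{equation}

A vector of non-zero type for $b$ meets no other block of colour $0$. For $t \in \{1,2,3\}$, let $z^t$ consist of the variables of type $t$ for some good block, and let $z^0$ consist of all the other variables. Note that $z^0$ contains every variable which has type $0$ for some good block.

Set $\chi(z) = 1$ if there is a point $z'$ of the box which agrees with $z$ on all the small groups of all the good blocks, and for which $DM(z')$ is generic. Set $\chi(z) = 0$ otherwise. This is a function of $z^0$, it does not depend on $\alpha$ or $\xi$, and it equals $1$ when $x$ is generic.

For every block $b$, let
\[
\Phi_b = e \Big( \sum_{j \in b} ( \alpha \cdot A_j + \xi_j / B ) x_j \Big).
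\]
Fix $z^0$. The product of the $\Phi_b$ over $b \notin \mathcal{G}$ has the form $u_1(z^1) u_2(z^2)$ with $|u_1| = |u_2| = 1$. For $b \in \mathcal{G}$, let $\Theta_b(z^1,z^2)$ be the average of $\Phi_b$ over $z^3$. These functions involve disjoint sets of variables. Define
\[
T_b(z^0) = \E \, \Theta_b(z^1_0, z^2_0) \overline{\Theta_b(z^1_1, z^2_0)} \, \overline{\Theta_b(z^1_0, z^2_1)} \Theta_b(z^1_1, z^2_1) \in [0,1],
\]
where the subscripts indicate independent copies. Two applications of the Cauchy--Schwarz inequality remove $u_1$ and $u_2$, and we obtain
\begin{equation}
\label{CS}
|S(\alpha, \xi)| \leq \E \, \chi(z^0) \prod_{b \in \mathcal{G}} T_b(z^0)^{1/4}.
\end{equation}

\medskip
\emph{Step 4: major arcs.} Let $P_0$ be $\Lambda + |\xi|$ times a large constant depending on $k$, $m$ and $A$, and let $P_0 \leq P \leq B^{\eta}$. Call a group \emph{short} if $Y_{\mu} \leq P$, and \emph{long} otherwise. Short groups are small, so they have type $0$. For $b \in \mathcal{G}$ with centre $i$, let $F_b$ be the set of $j \in b$ such that $\mu_j = \mu_i$ for all the long groups $\mu$ of $b$. For $j \in F_b$, we can write
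\[
x_j = E_j \prod_{\mu \text{ long}} y_{\mu}^{\mu_i},
\]
where the integer $E_j$ is determined by the short $y_{\mu}$. Put
\[
W_b = \sum_{j \in F_b} E_j A_j, \qquad Y_b = \prod_{\mu \text{ long}} Y_{\mu}^{\mu_i}.
\]
Since $i \in I$ and $\Lambda \leq P$, we have
\begin{equation}
\label{sizes}
Y_b \geq B P^{-kJ-1}, \qquad E_j \ll B / Y_b \leq P^{kJ+1}.
\end{equation}
The vector $W_b$ takes $O(P^J)$ values. We may assume that $rK \leq n$. By \eqref{generic} and the definition of $\chi$, any $r$ of the vectors $W_b$ are linearly independent when $\chi = 1$.

Say that $W \in \Z^r$ is \emph{resonant} for $\alpha$ if $\| q \alpha \cdot W \| \leq P^{kJ+4}/B$ for some integer $1 \leq q \leq P$. Let $\mathfrak{M}(P)$ be the set of $\alpha$ which have $r$ linearly independent resonant vectors among all the possible values of the $W_b$. There are $O(P^{(J+1)r})$ choices for these vectors and for the corresponding integers $q$. Each choice defines a surjective endomorphism of $(\R/\Z)^r$, which preserves measure. With $C_1 = \max((k+1)J + 5, 1/\eta)$, this remark and Cramer's rule give
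\begin{equation}
\label{arcs}
\meas \mathfrak{M}(P) \ll P^{C_1 r} B^{-r}, \qquad h(\alpha) \ll P^{C_1 r} \quad \text{for } \alpha \in \mathfrak{M}(P).
\end{equation}

\medskip
\emph{Step 5: the estimate for one block.} Assume that $h(\alpha) \ll P^{C_1 r}$. Let $T_b'$ be equal to $T_b$ if $W_b$ is not resonant, and to $0$ if it is. Let $C_2 = C(4J, kJ)$ be the constant of lemma \ref{Weyl}. We shall prove that
\begin{equation}
\label{one block}
\E T_b' \ll P^{-1/(2C_2)}.
\end{equation}

Fix values of the short $y_{\mu}$ of this one block, for which $W_b$ is not resonant. Let $y^t$ collect the long $y_{\mu}$ of type $t$. These variables are independent, and $\Phi_b = e(\phi(y^0,y^1,y^2,y^3))$ for a real polynomial $\phi$. The conditional expectation of $T_b$ is $\E e(\Psi)$, where
\[
\Psi = \sum_{s, s' \in \{0,1\}} (-1)^{s+s'} \phi \big( y^0, y^1_s, y^2_{s'}, y^3_{ss'} \big).
\]
This polynomial has at most $4J$ variables and degree at most $kJ$.

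The variables of type $3$ are already uniform on intervals. To the others we apply lemma \ref{smoothing}, with $\ell = \# \V$ and $Q = \max(P, h(\alpha))$. The vector $\alpha$ lies within $Q/B$ of a rational vector of denominator $q \leq Q$. Moreover $|\xi| \leq Q$, and $\partial x_j / \partial y_{\mu} \ll B / Y_{\mu}$ on the ranges considered. So $e(\Psi)$ satisfies \eqref{Lipschitz} in each variable. It remains to check that we only apply the lemma to non-negative functions. For fixed $y^0$, $y^1_0$ and $y^1_1$, the average of $e(\Psi)$ over the other variables is the square of an absolute value. We can therefore replace the coordinates of $y^0$, $y^1_0$ and $y^1_1$ by uniform variables, one at a time. The two copies of $y^1$ then again have the same law, so the same reasoning applies to $y^2_0$ and $y^2_1$. Since $P \leq Q \ll P^{C_1 r}$, we get
\[
\E e(\Psi) \ll P^{\varepsilon} \big( |\E^* e(\Psi)| + P^{-1} \big).
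\]
Under $\E^*$, each copy of $y_{\mu}$ is uniform on $[1, 2^{\ell} Y_{\mu}]$ or on $[Y_{\mu}, 2Y_{\mu})$.

Consider the monomial $\prod_{\mu \text{ long}} y_{\mu}^{\mu_i}$, written in the variables $y^0, y^1_0, y^2_0, y^3_{00}$. By \eqref{survive}, it occurs in $\Psi$ only through the term $s = s' = 0$. Its coefficient is thus $\alpha \cdot W_b + O(|\xi| / Y_b)$. Suppose that $|\E^* e(\Psi)| \geq P^{-1/C_2}$. Then lemma \ref{Weyl} and \eqref{sizes} provide $q \leq P$ with
\[
\| q \alpha \cdot W_b \| \ll P^2 / Y_b \leq P^{kJ+3} / B.
\]
As $P$ is large, $W_b$ is resonant, which is a contradiction. This proves \eqref{one block}.

\medskip
\emph{Step 6: integration.} Let $\alpha \notin \mathfrak{M}(P)$ satisfy $h(\alpha) \ll P^{C_1 r}$. When $\chi = 1$, fewer than $r$ of the $W_b$ are resonant. Hence \eqref{CS} gives
\[
|S(\alpha, \xi)| \leq \sum_{\substack{\mathcal{G}' \subset \mathcal{G} \\ \# \mathcal{G}' = \# \mathcal{G} - r}} \E \prod_{b \in \mathcal{G}'} (T_b')^{1/4}.
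\]
Each variable occurs in at most $k$ of the $T_b'$, and $0 \leq T_b' \leq 1$. By lemma \ref{Finner}, each expectation is at most $\prod_{b \in \mathcal{G}'} (\E T_b')^{1/(4k)}$. If $m \geq 2r/\kappa_1$, we deduce from \eqref{one block} that
\begin{equation}
\label{minor}
S(\alpha, \xi) \ll P^{-\kappa_2 m}, \qquad \kappa_2 = \frac{\kappa_1}{16 k C_2}.
\end{equation}

Put $P_j = 2^j P_0$. To each $\alpha$, attach the least $j \geq 0$ such that $P_j > B^{\eta}$ or $\alpha \in \mathfrak{M}(P_j)$. The $\alpha$ with a given index $j$ form a set of measure $\ll P_j^{C_1 r} B^{-r}$, on which $h(\alpha) \ll P_j^{C_1 r}$. This follows from \eqref{arcs} if $P_j \leq B^{\eta}$, and from $C_1 \geq 1/\eta$ otherwise. On this set we have $S(\alpha, \xi) \ll 2^{-j \kappa_2 m}$, trivially if $j = 0$ and by \eqref{minor} with $P = P_{j-1}$ if $j \geq 1$. The integral in \eqref{key bound} is therefore
\[
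\ll B^{-r} \sum_{j \geq 0} 2^{-j \kappa_2 m} P_j^{2 C_1 r} \ll P_0^{2 C_1 r} B^{-r},
\]
as soon as $\kappa_2 m > 2 C_1 r$. All our requirements are met when $C_0$ is large in terms of $k$.
\end{proof}

\subsection{Arithmetic functions}

From now on, $\V$ is again the set of all vectors of degree $k$. For a prime $p$, let $\operatorname{ord}_p(x)$ be the vector of the $p$-adic valuations of the $x_i$. We call $f : \Z_{\neq 0}^m \to \R_{\geq 0}$ \emph{admissible} if
\[
f(x) = f_{\infty}(x) \prod_p f_p(\operatorname{ord}_p(x)),
\]
where $f_{\infty}$ depends only on the signs of the $x_i$, and where each $f_p : \Z_{\geq 0}^m \to \{0,1\}$ equals $1$ in degrees $0$ and $k$ and vanishes in degrees $1, \dots, k-1$. Define $g_p$ by the identity of power series
\begin{equation}
\label{series}
\sum_w g_p(w) t^w = \prod_{v \in \V} (1 - t^v) \sum_w f_p(w) t^w,
\end{equation}
and set $g(D) = f_{\infty}(D) \prod_p g_p(\operatorname{ord}_p(D))$.

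\begin{lemma}
\label{convolution}
If $f$ is admissible, then $f(x)$ is the sum of $g(D)$ over the pairs $(D,z) \in \Z_{\neq 0}^m \times \Z_{>0}^{\V}$ with $DM(z) = x$. Moreover, for $\sigma > 1/(k+1)$,
\[
\sum_{D} |g(D)| \, |\Pi(D)|^{-\sigma} < \infty.
\]
\end{lemma}

\begin{proof}
The first assertion is \eqref{series}, read prime by prime. The right-hand side of \eqref{series} has constant term $1$ and no term of degree $1, \dots, k$. Its coefficients are at most $2^{\# \V}$ in absolute value. The Euler factors of the series are therefore $1 + O_{\sigma}(p^{-(k+1)\sigma})$.
\end{proof}

\subsection{Lemma for the major arcs}

Define $\pi : \R^{\V} \to \R^m$ by $\pi(t) = \sum_v t_v v$. Let $e_1, \dots, e_m$ be the standard basis of $\Z^m$. The lattice $\pi(\Z^{\V})$ contains $ke_i$ and $e_i - e_j$, so it is equal to
\[
\mathcal{L} = \{ w \in \Z^m : k \mid \deg w \},
\]
which has index $k$. We measure volumes on the fibres of $\pi$ with respect to the lattice $\Z^{\V} \cap \ker \pi$. With $\mathbf{1} = (1, \dots, 1)$, let
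\[
\mathcal{C} = \{ t \in \R_{\geq 0}^{\V} : \pi(t) = \mathbf{1} \}.
\]
This polytope contains a point with equal positive coordinates, so it has dimension $\varrho$ and positive volume.

For a dyadic box, $Z_{ke_i}$ is determined by $M_i(Z)$ and by the $\varrho$ coordinates $Z_v$ with $v \notin \{ke_1, \dots, ke_m\}$. Hence
\begin{equation}
\label{boxes}
\prod_v Z_v = \prod_i M_i(Z)^{1/k}, \qquad \# \{ Z : M(Z) = u \} \ll \log(B)^{\varrho} \quad \text{for } |u| \ll B.
\end{equation}

\begin{lemma}
\label{equi}
Let $w$ be a continuous function with compact support in $\R_{>0}^m$. Let $\psi$ be a function on $\Z^{\V}$, periodic modulo some integer, with mean value $\overline{\psi}$. Then
\[
\sum_{z \in \Z_{>0}^{\V}} \psi(z) w \Big( \frac{M(z)}{B} \Big) = \Big( \frac{\vol(\mathcal{C})}{k} \, \overline{\psi} \int w(x) \Pi(x)^{1/k - 1} \D x + o(1) \Big) B^{m/k} \log(B)^{\varrho}.
\]
\end{lemma}

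\begin{proof}
By \eqref{boxes}, the sum involves $O(\log(B)^{\varrho})$ dyadic boxes, each of volume $\ll B^{m/k}$. The relations $kv = \sum_i v_i (ke_i)$ show that no coordinate vanishes identically on $\ker \pi$. So only $O(\log(B)^{\varrho - 1} \log \log(B))$ of these boxes have a side shorter than $\log(B)$. On each of the other boxes, uniform continuity shows that the sum is $\overline{\psi}$ times the integral of $w(M(z)/B)$, up to $o(B^{m/k})$.

Let $V(s)$ be the volume of $\{ t \geq 0 : \pi(t) = s \}$. Taking the $\log(z_v)$ as variables and recalling that $\mathcal{L}$ has index $k$, we find
\[
\int_{[1,\infty)^{\V}} w \Big( \frac{M(z)}{B} \Big) \D z = \frac{B^{m/k}}{k} \int w(x) \Pi(x)^{1/k-1} V ( \log(Bx_1), \dots, \log(Bx_m) ) \D x.
\]
The function $V$ is homogeneous of degree $\varrho$, and it is non-decreasing in each variable because $ke_i \in \V$. The last factor is thus $(\vol(\mathcal{C}) + o(1)) \log(B)^{\varrho}$ on the support of $w$.
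\end{proof}

\section{Proof for the cyclic covers}

We choose $C(k)$ so that $m \geq C(k) r$ implies
\[
m \geq C_0 r, \qquad a \geq 4, \qquad \sigma := \frac1{k} - \frac{2 C_0 r}{m} > \frac1{k+1}.
\]
The condition $k \mid m$ is needed only for the statements about $X$, and plays no part in the estimation of $N_1(B)$.

\subsection{The universal torsor}

Assume that $k \mid m$. The hypersurface $Y \subset \PP(1, \dots, 1, m/k)$ given by $y^k = \Pi(x)$ is toric. Its lattice is $\mathcal{L} / \Z \mathbf{1}$, and its cones are the images of the proper faces of $\R_{\geq 0}^m$. The standard triangulation of the simplex with vertices $ke_1, \dots, ke_m$ is regular and unimodular \cite[Chapter III]{KKMS}. It defines a smooth projective toric variety $\widetilde{Y} \to Y$ whose rays are indexed by $\V$.

By Cox's construction \cite{Cox}, $\widetilde{Y} = \Omega / T$, where $T$ is a split torus of rank $\varrho + 1$ acting freely on an open set $\Omega \subset \mathbb{A}^{\V}$. The complement of $\Omega$ is a union of coordinate subspaces of codimension at least two. The map to $Y$ is given by $x_i = M_i(z)$ and $y = \prod_v z_v$. Let $\widetilde{X} \subset \widetilde{Y}$ be the inverse image of $X$, let $L$ be the pull-back of $\mathcal{O}(1)$, and let $\mathcal{T} \subset \mathbb{A}^{\V}$ be defined by \eqref{torsor}.

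\begin{lemma}
\label{geometry}
The variety $\widetilde{X}$ is a crepant resolution of $X$, and $-K_{\widetilde{X}} = aL$. The map $\mathcal{T} \cap \Omega \to \widetilde{X}$ is a universal torsor. The Picard group of $\widetilde{X}$ is split of rank $\varrho + 1$, and the effective cone is generated by the degrees of the $z_v$.
\end{lemma}

\begin{proof}
Let $z \in \mathcal{T}$ satisfy $M(z) \neq 0$. At least $r+1$ of the $M_i(z)$ are non-zero, and $z_{ke_i} \neq 0$ for these $i$. Differentiating with respect to these variables shows that $\mathcal{T}$ is smooth of codimension $r$ at $z$, and transverse to all the coordinate subspaces through $z$. In particular $\widetilde{X}$ is smooth.

The locus $M(z) = 0$ has codimension at least $m/k \geq r + 4$ in $\mathbb{A}^{\V}$. Therefore $\mathcal{T}$ is a complete intersection cone which is regular in codimension three. By Grothendieck's theorem \cite[XI, Corollaire 3.14]{SGA2}, its graded coordinate ring is factorial over $\overline{\Q}$. Its units are constant, and transversality shows that $\mathcal{T} \setminus \Omega$ has codimension at least two in $\mathcal{T}$. So $\mathcal{T} \cap \Omega$ is geometrically integral, with constant units and trivial Picard group. It follows that the torsor is universal and that the coordinate ring of $\mathcal{T}$ is the Cox ring of $\widetilde{X}$. This gives the Picard group and the effective cone.

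Finally, $-K_{\widetilde{Y}}$ is the degree of $\prod_v z_v$, which is $(m/k) L$. Adjunction gives $-K_{\widetilde{X}} = aL$, and this is the pull-back of $-K_X$.
\end{proof}

\subsection{Calculation of Peyre's constant}

For $p \leq \infty$, let $\nu_p(t)$ be the number of $y \in \Q_p$ with $y^k = t$. A basis of $\Z^m \cap \ker A$ identifies the kernel of $A$ over $\Q_p$ with $\Q_p^n$, and we let $\lambda_p$ be the resulting Haar measure. For any $m$, define
\begin{align*}
\omega_{\infty} &= \int_{Ax = 0, \ |x| \leq 1} \nu_{\infty}(\Pi(x)) |\Pi(x)|^{1/k-1} \D \lambda_{\infty}, \\
\omega_p &= \int_{Ax = 0, \ \max_i |x_i|_p = 1} \nu_p(\Pi(x)) |\Pi(x)|_p^{1/k-1} \D \lambda_p,
\end{align*}
and
\begin{equation}
\label{c1}
c_1 = \frac{\vol(\mathcal{C})}{2} \, \omega_{\infty} \prod_p \Big( 1 - \frac1{p} \Big)^{\varrho} \omega_p.
\end{equation}

To see that the integrals converge, note that $|\Pi(x)|_p^{-s}$ is the geometric mean of the functions $\prod_{i \in F} |x_i|_p^{-sm/n}$, where $F$ runs over the sets of $n$ indices. Each such set gives coordinates on the fibres of $A$. By H\"older's inequality, for $p$ finite and $0 \leq s < n/m$,
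\begin{equation}
\label{Holder}
\sup_{t \in \Z_p^r} \int_{x \in \Z_p^m, \ Ax = t} |\Pi(x)|_p^{-s} \D \lambda_p < \infty,
\end{equation}
where $\lambda_p$ is translated to the fibre. The same argument applies over $\R$, and $1 - 1/k < n/m$ because $a > 0$.

The integrals are also positive. Indeed, there is a primitive integral vector of $\ker A$ whose only zero coordinate is $x_1$. The restriction of $\Pi$ to $\ker A$ is a submersion there, so its values are non-zero $k$-th powers on a non-empty open set nearby. The absolute convergence of the product is checked in section \ref{Conclusion}.

Now assume that $k \mid m$. By lemma \ref{geometry}, the dual of the effective cone consists of the $t \in \R_{\geq 0}^{\V}$ with $\pi(t) = d \mathbf{1}$ for some $d$, and then $\langle L, t \rangle = d$. Since $\mathbf{1} \in \mathcal{L}$, the linear form $d$ maps the dual of the Picard lattice onto $\Z$. Peyre's invariant is therefore
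\[
\alpha(\widetilde{X}) = \frac1{\varrho !} \int_0^{\infty} e^{-ad} \vol(\mathcal{C}) d^{\varrho} \D d = \frac{\vol(\mathcal{C})}{a^{\varrho + 1}},
\]
and $\beta(\widetilde{X}) = 1$ since the Picard group is split.

Let $u_1, \dots, u_n$ be coordinates on $\Z^m \cap \ker A$. The bundle $K_{\widetilde{X}} + aL$ is trivialized by
\[
y^{1-k} \sum_i (-1)^i u_i \D u_1 \wedge \dots \wedge \widehat{\mathrm{d} u_i} \wedge \dots \wedge \mathrm{d} u_n.
\]
Integrating along the lines through the origin, we see that the local Tamagawa volumes for the height $H^a$ are $a \omega_{\infty} / 2$ and $(1 - 1/p)^{-1} \omega_p$. The convergence factors are $(1 - 1/p)^{\varrho + 1}$. The prediction for the number of points with $H^a \leq B^a$ is thus
\[
\frac{\vol(\mathcal{C})}{a^{\varrho+1}} \cdot \frac{a \omega_{\infty}}{2} \prod_p \Big( 1 - \frac1{p} \Big)^{\varrho} \omega_p \cdot B^a \log(B^a)^{\varrho} = c_1 B^a \log(B)^{\varrho}.
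\]

\subsection{Restriction of the domain}

For $D \in \Z_{\neq 0}^m$, let $N_D(B)$ be the number of $z \in \Z_{>0}^{\V}$ such that $x = DM(z)$ is generic, $Ax = 0$ and $|x| \leq B$. The next lemma will allow us to fix $D$ and to stay away from the coordinate hyperplanes.

\begin{lemma}
\label{upper}
Uniformly in $D$, we have
\[
N_D(B) \ll |\Pi(D)|^{-\sigma} B^a \log(B)^{\varrho}.
\]
For $0 < \delta \leq 1$, the points with $\min_i |x_i| \leq \delta B$ contribute $\ll \delta^{\sigma} B^a \log(B)^{\varrho}$.
\end{lemma}

\begin{proof}
Only the dyadic boxes with $|D_i| M_i(Z) \leq B$ for all $i$ contribute. For such a box, set
\begin{equation}
\label{Lambda}
\Lambda = \prod_i \big( B / M_i(Z) \big)^{2/m}.
\end{equation}
At most $m/2$ of the ratios $B / M_i(Z)$ exceed $\Lambda$, so lemma \ref{key} applies. By orthogonality and \eqref{boxes}, the contribution of the box is at most
\[
\Big( \prod_v Z_v \Big) \int_{(\R/\Z)^r} S(\alpha, 0) \D \alpha \ll \Big( \prod_v Z_v \Big) \Lambda^{C_0 r} B^{-r} = B^a \prod_i \Big( \frac{M_i(Z)}{B} \Big)^{\sigma}.
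\]
The $M_i(Z)$ are powers of two, so both assertions follow from \eqref{boxes} by summing geometric series.
\end{proof}

\subsection{Summing over the torsor variables}

For $\gamma \in (\Q/\Z)^r$, let $s_D(\gamma)$ be the mean value of the periodic function $z \mapsto e(\gamma \cdot A(DM(z)))$. Let $\mathcal{O}_D$ be the open orthant of $\R^m$ containing $D$, and put
\[
\mathfrak{S}_D = \sum_{\gamma} s_D(\gamma), \qquad \mathfrak{J}_D = \int_{x \in \mathcal{O}_D, \ Ax = 0, \ |x| \leq 1} |\Pi(x)|^{1/k-1} \D \lambda_{\infty}.
\]

\begin{lemma}
\label{fixed D}
Uniformly in $D$, we have $\sum_{\gamma} |s_D(\gamma)| \ll |\Pi(D)|^{1/k - \sigma}$. For fixed $D$,
\[
N_D(B) = \Big( \frac{\vol(\mathcal{C})}{k} \, \frac{\mathfrak{S}_D \mathfrak{J}_D}{|\Pi(D)|^{1/k}} + o(1) \Big) B^a \log(B)^{\varrho}.
\]
\end{lemma}

\begin{proof}
Let $w$ be smooth, with compact support in $\mathcal{O}_D \cap (-1,1)^m$. On each dyadic box with $|D_i| M_i(Z) \leq B$ for all $i$, let $\chi$ be the function given by lemma \ref{key} for the choice \eqref{Lambda}. With $x = DM(z)$, define
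\[
\Sigma(\alpha) = \sum_z \chi(z) w(x/B) e(\alpha \cdot Ax).
\]
Write $w(x/B) = \int \widehat{w}(\xi) e(\xi \cdot x / B) \D \xi$ on each box. Since $\widehat{w}$ decays rapidly, lemma \ref{key} and the summation made in the proof of lemma \ref{upper} give
\begin{equation}
\label{L1}
\int_{(\R/\Z)^r} h(\alpha) |\Sigma(\alpha)| \D \alpha \ll_w |\Pi(D)|^{-\sigma} B^a \log(B)^{\varrho}.
\end{equation}

Fix $\gamma \in (\Q/\Z)^r$ and $\beta \in \R^r$. The non-generic vectors form a closed cone of Lebesgue measure zero. By lemma \ref{equi}, dropping $\chi$ therefore changes $\Sigma(\alpha)$ by $o(B^{m/k} \log(B)^{\varrho})$. The same lemma then yields
\begin{equation}
\label{limit}
\lim_{B \to \infty} \frac{\Sigma(\gamma + \beta/B)}{B^{m/k} \log(B)^{\varrho}} = \frac{\vol(\mathcal{C})}{k |\Pi(D)|^{1/k}} s_D(\gamma) I_w(\beta),
\end{equation}
where
\[
I_w(\beta) = \int w(x) |\Pi(x)|^{1/k-1} e(\beta \cdot Ax) \D x.
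\]
The quotient in \eqref{limit} is bounded. The function $I_w$ decays rapidly and, as $A\Z^m = \Z^r$, Fourier inversion gives
\[
\int_{\R^r} I_w(\beta) \D \beta = \int_{Ax = 0} w(x) |\Pi(x)|^{1/k-1} \D \lambda_{\infty}.
\]

For fixed $R \geq 1$, consider the arcs formed by the $\gamma + \beta/B$, with $\gamma$ of order at most $R$ and $|\beta| \leq R$. They are disjoint when $B$ is large. Integrate $|\Sigma|$ over them, and let $B$ and then $R$ tend to infinity. Comparing \eqref{limit} with \eqref{L1}, for one fixed non-zero $w \geq 0$ in each orthant, proves the first assertion.

Outside these arcs we have $h(\alpha) > R$, so by \eqref{L1} their complement contributes $\ll R^{-1} B^a \log(B)^{\varrho}$ to the integral of $\Sigma$. Taking the limits in the same order, we get
\[
\lim_{B \to \infty} \frac1{B^a \log(B)^{\varrho}} \sum_{z : \, Ax = 0} \chi(z) w(x/B) = \frac{\vol(\mathcal{C}) \mathfrak{S}_D}{k |\Pi(D)|^{1/k}} \int_{Ax = 0} w(x) |\Pi(x)|^{1/k-1} \D \lambda_{\infty}.
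\]
This expresses the vague convergence of a family of positive measures. The limit measure gives no mass to the non-generic vectors, nor to the hyperplanes on which a coordinate is constant. We may therefore replace $w$ by the indicator function of the generic $x \in \mathcal{O}_D$ with $\delta < |x_i| \leq 1/2$ for all $i$. On this set $\chi = 1$. Lemma \ref{upper} allows us to let $\delta$ tend to $0$, which gives an asymptotic formula for $N_D(B/2)$. The limit measure is homogeneous of degree $a$, and the second assertion follows.
\end{proof}

Lemmas \ref{convolution}, \ref{upper} and \ref{fixed D} now give the following result, by dominated convergence.

\begin{lemma}
\label{general}
If $f$ is admissible, then
\[
\sum_{\substack{x \in \Z^m \ \mathrm{generic} \\ Ax = 0, \ |x| \leq B}} f(x) = (c_f + o(1)) B^a \log(B)^{\varrho}, \qquad c_f = \frac{\vol(\mathcal{C})}{k} \sum_{D} \frac{g(D) \mathfrak{S}_D \mathfrak{J}_D}{|\Pi(D)|^{1/k}},
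\]
and the series converges absolutely.
\end{lemma}

\subsection{Conclusion}
\label{Conclusion}

Take $f_{\infty}(x) = \nu_{\infty}(\Pi(x))$, and let $f_p$ be the indicator function of the $w \in \mathcal{L}$ with $\min_i w_i = 0$. Since $m > k$, this defines an admissible function, and the sum in lemma \ref{general} is $2N_1(B)$. We have to show that $c_f = 2c_1$ and that $c_1 > 0$.

By the Chinese remainder theorem, $\mathfrak{S}_D = \prod_p \sigma_p(D)$, where $\sigma_p(D)$ is the sum of $s_D(\gamma)$ over the $\gamma$ whose order is a power of $p$. Equivalently,
\[
\sigma_p(D) = \lim_{j \to \infty} p^{rj} \meas \{ z \in \Z_p^{\V} : A(DM(z)) \equiv 0 \bmod p^j \}.
\]
As $\pi(\Z^{\V}) = \mathcal{L}$, the homomorphism $M$ maps $(\Z_p^{\times})^{\V}$ onto
\[
G_p = \{ u \in (\Z_p^{\times})^m : \Pi(u) \text{ is a $k$-th power in } \Z_p^{\times} \}.
\]
If $g(D) \neq 0$, then $\Pi(D)$ is the $k$-th power of an integer. Writing $w = \operatorname{ord}_p(D)$ and $p^w = (p^{w_1}, \dots, p^{w_m})$, we then have $D \in p^w G_p$, and hence $\sigma_p(D) = \sigma_p(p^w)$. The sum over the signs of $D$ produces $\omega_{\infty}$, and we obtain
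\begin{equation}
\label{Euler}
c_f = \frac{\vol(\mathcal{C})}{k} \, \omega_{\infty} \prod_p \sigma_p', \qquad \sigma_p' = \sum_w g_p(w) p^{-\deg(w)/k} \sigma_p(p^w).
\end{equation}
The first assertion of lemma \ref{fixed D} shows that $\sum_p |\sigma_p(\mathbf{1}) - 1|$ converges and that $\sigma_p' = \sigma_p(\mathbf{1}) + O(p^{-(k+1)\sigma})$. So the product converges absolutely.

\begin{lemma}
\label{local}
For every prime $p$, we have $\sigma_p' = |k|_p^{-1} (1 - 1/p)^{\varrho} \omega_p$.
\end{lemma}

\begin{proof}
The series $\sum_w f_p(w) t^w$ is the Hilbert series of a quotient of the $k$-th Veronese subring of $\Q[t_1, \dots, t_m]$ by a monomial ideal. This subring is generated by the $t^v$ with $v \in \V$, so \eqref{series} is a polynomial. The sum defining $\sigma_p'$ is therefore finite, and
\begin{equation}
\label{density}
\sigma_p' = \lim_{j \to \infty} p^{rj} \mu_p \{ x \in \Z_p^m : Ax \equiv 0 \bmod p^j \}.
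\end{equation}
Here $\mu_p$ is the sum over $w$ of $g_p(w) p^{-\deg(w)/k}$ times the image of the Haar measure of $\Z_p^{\V}$ under $z \mapsto p^w M(z)$.

The $z$ with valuation vector $t$ form a set of measure $(1-1/p)^{\varrho + m} p^{-\deg(\pi(t))/k}$, which $M$ spreads uniformly over $p^{\pi(t)} G_p$. By \eqref{series}, $\mu_p$ is thus carried by the cosets $p^w G_p$ with $w \in \mathcal{L}$. It is uniform on each of them, with total mass $f_p(w) (1-1/p)^{\varrho + m} p^{-\deg(w)/k}$.

The index of $G_p$ in $(\Z_p^{\times})^m$ is $\nu_p(1) / |k|_p$. So the measure $\nu_p(\Pi(x)) |\Pi(x)|_p^{1/k-1} \D x$, which is carried by the same cosets and is uniform on each, gives $p^w G_p$ the mass $|k|_p (1-1/p)^m p^{-\deg(w)/k}$. It follows that $\mu_p$ is the restriction to primitive vectors of
\[
|k|_p^{-1} (1 - 1/p)^{\varrho} \nu_p(\Pi(x)) |\Pi(x)|_p^{1/k-1} \D x.
\]
Its density is locally constant away from $\Pi(x) = 0$. By \eqref{Holder} with $1 - 1/k < s < n/m$, this density is uniformly integrable on the fibres $Ax = t$. Its integral over the fibre is therefore continuous at $t = 0$, and the lemma follows from \eqref{density}.
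\end{proof}

Since $\prod_p |k|_p^{-1} = k$, lemma \ref{local} and \eqref{Euler} give $c_f = 2c_1$. The product in \eqref{c1} converges absolutely and all its factors are positive, so $c_1 > 0$. This proves theorem \ref{main} for $i = 1$.

\section{Proof for the weak Campana points}

\subsection{The predicted exponents}

Let $\Delta_i$ be the hyperplane $x_i = 0$ in the projective space $\PP^{n-1}$ defined by $Ax = 0$, and let $\Delta = (1 - 1/k) \sum_i \Delta_i$. We use the integral model given by these equations. A primitive $x$ with $\Pi(x) \neq 0$ is a weak Campana point when, for each prime $p$, the sum of the valuations of the $x_i$ is either $0$ or at least $k$. Thus $N_2(B)$ counts the weak Campana points of height at most $B$ on a dense open subset.

By \cite[Theorem 1.7]{Moerman}, the conjectured exponent of $B$ is the least $t$ such that $tL + K_{\PP^{n-1}} + \Delta$ is effective, where $L$ is the hyperplane class. This is $n - m(1 - 1/k) = a$. For this value of $t$ the adjoint class is zero. Moreover, any intersection of at most $k$ of the $\Delta_i$ is non-empty and irreducible. By the same theorem, the conjectured exponent of $\log(B)$ is then the number of $v \in \V$ other than $ke_1, \dots, ke_m$, which is $\varrho$.

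\subsection{Conclusion}

Take $f_{\infty} = 1$, and let $f_p$ be the indicator function of the $w$ such that $\min_i w_i = 0$ and $\deg w \notin \{1, \dots, k-1\}$. This defines an admissible function, for which the sum in lemma \ref{general} is $2N_2(B)$. Hence
\[
N_2(B) = (c_2 + o(1)) B^a \log(B)^{\varrho}, \qquad c_2 = c_f / 2.
\]
A non-zero $k$-th power is $k$-full and has at most two integral $k$-th roots, so $N_2(B) \geq N_1(B)/2$. Therefore $c_2 \geq c_1/2 > 0$, and theorem \ref{main} is proved.

\end{document}
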